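# The singularity probability of random symmetric sign matrices is $(1/2+o(1))^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a uniformly random symmetric $n\times n$ sign matrix is singular with probability $(1/2+o(1))^n$. The best previous bound was $e^{-cn}$ for a small constant $c$. We obtain the same rate for the adjacency matrix of $G(n,1/2)$, and exact asymptotics for $G(n,p)$ with fixed $p\ne1/2$. For sign matrices with independent entries, we show that the singularity probability is $2n(n-1)2^{-n}+(3/8+o(1))^n$. The main tool says that, with overwhelming probability, a lattice of superexponential index containing the columns of a nonsingular random matrix contains very few vertices of the cube.

## 1. Introduction

Let $M_n$ be a uniformly random $n\times n$ matrix with entries $\pm1$. Let $Q_n$ be a uniformly random symmetric matrix of the same kind.

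### Previous results

Kahn, Komlós and Szemerédi [KKS] proved that $\mathbb P(\det M_n=0)$ is exponentially small. Tao and Vu [TV1] obtained the bound $(3/4+o(1))^n$, and Bourgain, Vu and Wood [BVW] obtained $(2^{-1/2}+o(1))^n$. Tikhomirov [Ti] found the correct rate $(1/2+o(1))^n$. Jain, Sah and Sawhney [JSS1] proved exact asymptotics for independent entries with a non-uniform finitely supported law. Recently Hu, Song and Wu [HSW] proved that
$$\mathbb P(\det M_n=0)=2n(n-1)2^{-n}+O_\varepsilon(n^{1+\varepsilon}2^{-n}).$$
The next term is conjectured to come from dependencies among four rows or columns, and to have exponential rate $3/8$; see [AD].

Much less is known for symmetric matrices. Costello, Tao and Vu [CTV] proved that $\mathbb P(\det Q_n=0)\to0$. After improvements including [N, Ve, FJ, CMMM], Campos, Jenssen, Michelen and Sahasrabudhe [CJMS] proved the bound $e^{-cn}$ for some $c>0$. A well-known conjecture states that the truth is $(1/2+o(1))^n$; see [Vu].

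### New results

We prove this conjecture.

**Theorem 1.** $\mathbb P(\det Q_n=0)=(1/2+o(1))^n$.

It follows from a result on $0/1$ matrices. For fixed $p\in(0,1)$ put
$$\theta=p^2+(1-p)^2,\qquad \kappa=\max\Big\{p^p(1-p)^{1-p},\ \sqrt{\theta\,(\theta^2+(1-\theta)^2)}\Big\}.$$
If $p=1/2$, then $\kappa=\theta=1/2$. Otherwise $\kappa<\theta$.

**Theorem 2.** Let $A$ be a symmetric $n\times n$ matrix with independent Bernoulli$(p)$ entries above the diagonal and any fixed $0/1$ diagonal. Uniformly in the diagonal,
$$\mathbb P(A\text{ is singular, and its columns are nonzero and distinct})\le(\kappa+o(1))^n. \tag{1}$$
Consequently, the adjacency matrix of $G(n,1/2)$ is singular with probability $(1/2+o(1))^n$. For $p\neq1/2$, that of $G(n,p)$ is singular with probability
$$n(1-p)^{n-1}+\binom n2(1-p)\theta^{n-2}+O\big((\theta-c_p)^n\big),\qquad c_p>0. \tag{2}$$

The same method determines the second exponential rate for independent entries.

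**Theorem 3.** $\mathbb P(\det M_n=0)-2n(n-1)2^{-n}=(3/8+o(1))^n$.

We do not determine the subexponential factors in Theorems 1 and 3.

### The idea

Suppose that the symmetric integer matrix $\begin{pmatrix}B&x\\x^T&a\end{pmatrix}$ is singular and $B$ is not. Then $x^TB^{-1}x$ is an integer. This forces the order of $x$ in the cokernel of $B$ to be at most $|\det B|^{1/2}$. Typically $|\det B|=n^{n/2+o(n)}$, so $x$ and the columns of $B$ lie in a lattice of superexponential index.

Sections 3 and 4 show that every such lattice contains only $e^{o(n)}$ vertices of the cube, outside an event of negligible probability. They also treat a real analogue, which is needed when $\det B$ is unusually small. Section 5 shows that $e^{o(n)}$ lattices suffice. Thus, if the deleted column is chosen well, $B$ determines a list of $e^{o(n)}$ candidates for $x$.

The main external input is the reverse Minkowski theorem of Regev and Stephens-Davidowitz [RS]. We also borrow several ideas. The closure operation in Section 3 is a relative form of the Stuhler–Grayson filtration [G]. Maximal dissociated sets are used as in inverse Littlewood–Offord theory [TV2]. As in [NW], we exploit the fact that a determinant has few prime factors. The restriction to typical columns when $p\ne1/2$ follows [JSS1].

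### Conventions

We treat two models together.

* **Model S** is the model of Theorem 2. Its set of values is $\Omega=\{0,1\}$.
* **Model I** is $M_n$. Here $\Omega=\{-1,1\}$, and we put $p=1/2$.

Let $\beta=\max(p,1-p)$. The Euclidean norm is $|\cdot|$, and $B_j$ is the $j$th column of $B$. A vector is *ternary* if it lies in $\{0,\pm1\}^n$. The letter $\ell$ denotes a prime, with valuation $\nu_\ell$. We always take $n$ large in terms of the fixed parameters. Constants and $o(\cdot)$ terms may depend on those parameters, but not on the diagonal.

## 2. Facts about lattices

The determinant of a lattice is its covolume in its own span. The zero lattice has determinant $1$. Every sublattice of $\mathbb Z^n$ has determinant at least $1$.

**(L1) Minkowski's theorem.** A lattice $L$ of rank $d\geq 1$ has a nonzero vector of length at most $\sqrt d\,(\det L)^{1/d}$.

**(L2) Volume bound.** Suppose $L$ has rank $d\ge1$ and contains $d$ independent vectors of length at most $a$. Then it has at most
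$$\big(5(R+da)/\sqrt d\big)^d/\det L$$
points of length at most $R$. Indeed, their Voronoi cells lie in the ball of radius $R+da$, and the unit ball has volume at most $(5/\sqrt d)^d$.

**(L3) Reverse Minkowski theorem** [RS, Theorem 1.2]. If $L$ has rank $d$ and all its sublattices have determinant at least $1$, then $\sum_{x\in L}e^{-\pi t^2|x|^2}\le3/2$ for $t=10(\log d+2)$.

We use the following rescaled consequence. Suppose that $\operatorname{rank}L\le n$ and that $\det L'\ge\lambda^{\operatorname{rank}L'}$ for every sublattice $L'$. Then $L$ has at most
$$2\exp\big(C(R\log n/\lambda)^2\big)$$
points of length at most $R$, where $C$ is absolute.

**(L4) Heights.** The height of a rational subspace $V\subseteq\mathbb R^n$ is $H(V)=\det(V\cap\mathbb Z^n)$. If $U\subseteq V$ is rational, the projection of $V\cap\mathbb Z^n$ to $U^\perp$ has determinant $H(V)/H(U)$. For all rational $U,V$,
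$$H(U\cap V)H(U+V)\le H(U)H(V).$$
To see this, project to $(U\cap V)^\perp$. The images of $U\cap\mathbb Z^n$ and $V\cap\mathbb Z^n$ form a direct sum of finite index in the image of $(U+V)\cap\mathbb Z^n$. The determinant of a direct sum is at most the product of the two determinants.

## 3. There are few closed subspaces of small height

All subspaces in this section are rational. Put
$$\tau=\sqrt{\log n},\qquad \varphi(V)=\log H(V)+\tau\dim V.$$
By (L4),
$$\varphi(U\cap V)+\varphi(U+V)\le\varphi(U)+\varphi(V).\tag{3}$$
Call $V$ *closed* if $\varphi(V')>\varphi(V)$ for every $V'\supsetneq V$. The zero subspace is closed.

Given $U$, let $\overline U$ minimize $\varphi$ among subspaces containing $U$, and have the largest dimension among the minimizers. It exists because there are finitely many subspaces of bounded height, and it is closed. If $V\supseteq U$ is closed, then (3) gives $\varphi(\overline U+V)\le\varphi(V)$, so $\overline U\subseteq V$. Thus $\overline U$ is the smallest closed subspace containing $U$.

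Define
$$\mathcal V=\{\overline U:\ U\text{ is spanned by ternary vectors and }\varphi(\overline U)\le2\tau n\}.$$

**Lemma 4.** $|\mathcal V|\le e^{o(n^2)}$.

*Proof.* Let $V=\overline U\in\mathcal V$ and put $\rho=\sqrt n\,e^{-2\tau}$. We build a chain of closed subspaces from $V_0=0$ to $V$. Given $V_j\subsetneq V$, let $\pi_j$ be the projection to $V_j^\perp$. Choose $w\in V\setminus V_j$ as follows.

* *Short step.* If $\pi_j(V\cap\mathbb Z^n)$ has a nonzero vector of length at most $\rho$, let $w$ be such a vector.
* *Long step.* Otherwise, let $w$ be a ternary vector in $U\setminus V_j$. One exists, because $U\subseteq V_j$ would imply $V\subseteq V_j$.

Set $V_{j+1}=\overline{V_j+\mathbb Rw}\subseteq V$. We reach $V$ in at most $n$ steps.

Since $V_j$ is closed, every rank $d$ sublattice of $\pi_j(\mathbb Z^n)$ has determinant at least $e^{-\tau d}$. By (L3), given $V_j$ there are at most
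$$2\exp(Cne^{-2\tau}\log^2n)=e^{o(n)}$$
possible vectors $w$ for a short step. There are at most $3^n$ for a long step.

It remains to show that long steps are rare. Put $\Phi(Y)=\log H(Y)+3\tau\dim Y\ge 0$. Suppose step $j$ is long, let $j'>j$, and write $d=\dim V_{j'}-\dim V_j$. The lattice $\pi_j(V_{j'}\cap\mathbb Z^n)$ has no nonzero vector of length at most $\rho$. So (L1) gives $H(V_{j'})/H(V_j)\ge(\rho/\sqrt d)^d$, and hence
$$\Phi(V_{j'})-\Phi(V_j)\ge\frac d2\log\frac nd+\tau d\ge\frac12\log n.$$
Apply this from each long step to the next one, and from the last one to the end of the chain. Since $\Phi(V)\le4\tau n$, there are at most $8\tau n/\log n=o(n)$ long steps.

The types of the steps and the vectors $w$ determine $V$. Therefore $|\mathcal V|\le2^{n+1}(e^{o(n)})^n(3^n)^{o(n)}=e^{o(n^2)}$. ∎

## 4. Traps

Let $B$ be a nonsingular $n\times n$ matrix with entries in $\Omega$. A *$(\delta,\eta)$-trap* for $B$ is a pair $(\Lambda,K)$, where $\Lambda$ is a lattice and $K$ is a real $n\times n$ matrix, such that:

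* **(T1)** $B\mathbb Z^n\subseteq\Lambda\subseteq\mathbb Z^n$, and $|KB_j|\le1$ for all $j$.
* **(T2)** The group $2(\mathbb Z^n/\Lambda)$ is generated by at most $\eta n$ elements, and $\operatorname{rank}K\le\eta n$.
* **(T3)** $[\mathbb Z^n:\Lambda]\,\det(\mathrm{Id}+K^TK)^{1/2}\ge n^{\delta n}$.

The trap *catches* the points $x\in\Omega^n\cap\Lambda$ with $|Kx|\le1$. The main case to keep in mind is $K=0$.

**Theorem 5.** For all $\varepsilon,\delta\in(0,1)$ there are $\eta,c>0$ such that, in either model,
$$\mathbb P\big(B\text{ is nonsingular and has a }(\delta,\eta)\text{-trap catching more than }2^{\varepsilon n}\text{ points}\big)\le e^{-cn^2}.$$

*Proof.* Set
$$k=\lceil\varepsilon n/2\rceil,\quad C_0=\lceil16/\varepsilon\rceil,\quad T=n^{C_0},\quad R=n^{C_0+5},\quad \eta=\frac{\delta}{8(2C_0+6)}.$$
For each $V\in\mathcal V$ that contains $k$ independent ternary vectors, fix such vectors $z_1,\dots,z_k$ in advance.

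Steps 1–3 are deterministic. In them, $B$ has a trap $(\Lambda,K)$ catching a set $S$ with $|S|>2^{\varepsilon n}$. Put $\|x\|_*^2=|x|^2+|Kx|^2$, and write $\det_*$ for determinants in this Euclidean structure. Condition (T3) says that $\det_*\Lambda\ge n^{\delta n}$. The points of $S$ and the columns of $B$ have $*$-norm at most $2\sqrt n$.

**Step 1. A member of $\mathcal V$ whose short vectors lie in few cosets of $\Lambda$.**

Choose a sublattice $W\subseteq\Lambda$, of any rank, that minimizes $\det_*(W)/(\log n)^{2\operatorname{rank}W}$. Let $E$ be its span. Then $W=\Lambda\cap E$, and comparison with the zero lattice gives
$$1\le H(E)\le\det W\le{\det}_*W\le(\log n)^{2n}=n^{o(n)}.\tag{4}$$

Project $\Lambda$ to the $*$-orthogonal complement of $E$. By minimality, the image satisfies the hypothesis of (L3) with $\lambda=\log^2n$. Hence $S$ meets only $e^{o(n)}$ cosets of $W$, and some coset contains at least $2^k$ points of $S$.

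Let $U\subseteq E$ be spanned by the differences of these points. It is spanned by ternary vectors. Also $\dim U\ge k$, because an affine subspace of dimension $d$ contains at most $2^d$ points of $\Omega^n$. Put $V=\overline U$. By (4), $\varphi(V)\le\varphi(E)\le2\tau n$. So $V\in\mathcal V$, and its vectors $z_1,\dots,z_k$ are defined.

We claim that
$$\{z\in V\cap\mathbb Z^n:|z|\le R\}\ \text{ meets at most }n^{o(n)}\text{ cosets of }W.\tag{5}$$
Since $U\subseteq V\cap E$, we have $\varphi(V\cap E)\ge\varphi(V)$. So (3) gives $\varphi(V+E)\le\varphi(E)$, and therefore
$$d:=\dim(V+E)-\dim E\le\tau^{-1}\log H(E)=o(n).$$

Project the set in (5) to $E^\perp$, using the usual inner product. The projections generate a lattice of rank at most $d$. Its determinant is at least $1/H(E)$, because its preimage in $\mathbb Z^n$ has determinant at least $1$. By (L2), there are at most $(10nR)^dH(E)$ projections. Each fibre meets at most $[E\cap\mathbb Z^n:W]=\det W/H(E)$ cosets of $W$. The total is at most $(10nR)^d\det W=n^{o(n)}$, which proves (5).

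**Step 2. Large dissociated sets of coordinates.**

Let
$$\mathcal P=\Big\{Bu+\sum_{t=1}^kc_tz_t:\ u\in\mathbb Z^n,\ c\in\mathbb Z^k,\ \|u\|_\infty,\|c\|_\infty\le2T\Big\}.$$
For each integer $1\le m\le2T$, let $I_m\subseteq[n]$ be maximal subject to the condition
$$my\notin\mathcal P\quad\text{for every nonzero ternary }y\text{ supported on }I_m.\tag{6}$$
We claim that $|I_m|\ge\delta n/4$.

By maximality, for each $j\notin I_m$ there is a ternary vector $y^{(j)}$, supported on $I_m\cup\{j\}$, with $j$th coordinate $1$ and with $my^{(j)}\in\mathcal P$. For $x\in\{0,\dots,n-1\}^n$ put
$$x^\circ=x-\sum_{j\notin I_m}x_jy^{(j)}.$$
Then $x^\circ$ is supported on $I_m$, and $\|x^\circ\|_\infty\le n^2$. Moreover,
$$m(x-x^\circ)=Bu(x)+z(x),$$
where $u(x)\in\mathbb Z^n$ and $z(x)\in V\cap\mathbb Z^n$ satisfy $\|u(x)\|_1\le R$ and $|z(x)|\le R$.

We partition $\{0,\dots,n-1\}^n$ in three stages.

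*First*, partition according to $x^\circ$ and the coset $z(x)+W$. By (5), this gives at most $n^{3|I_m|+o(n)}$ classes. If $x,x'$ lie in the same class, then
$$m(x-x')=Bu+w,\qquad u\in\mathbb Z^n,\quad w\in W,\quad \|u\|_1,|w|\le2R.\tag{7}$$

*Second*, split each class according to the coset $x+\Lambda$. By (7), the difference $x-x'$ is $m$-torsion in $G=\mathbb Z^n/\Lambda$. Doubling maps the $m$-torsion of $G$ into that of $2G$, with kernel of size at most $2^n$. By (T2), each class therefore splits into at most $2^n(2T)^{\eta n}$ parts.

*Third*, split according to the approximate value of $Kx$. Let $r=\operatorname{rank}K$. Let $\mu_1,\dots,\mu_r$ be the singular values of $K|_E:E\to\operatorname{im}K$, padded with zeros if necessary. By (4),
$$\prod_i(1+\mu_i^2)^{1/2}={\det}_*W/\det W\le n^{o(n)}.$$
By (7) and (T1), in a suitable orthonormal basis of $\operatorname{im}K$, the $i$th coordinate of $K(x-x')$ has absolute value at most $2R(1+\mu_i)$. Cut this box into cubes of side $n^{-1/2}$. This splits each class into at most $(8R\sqrt n)^{\eta n}n^{o(n)}$ parts, within which $|K(x-x')|\le1$.

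There are now at most $n^{3|I_m|+(2C_0+6)\eta n+o(n)}$ classes. Within a class, $x-x'\in\Lambda$ and $\|x-x'\|_*\le2n^{3/2}$. Apply (L2) to $\Lambda$ in the $*$-norm, using the columns of $B$ as the independent vectors. It shows that each class has at most $(20n)^nn^{-\delta n}$ elements. The classes cover $n^n$ points, so
$$\delta n\le3|I_m|+\delta n/8+o(n).$$
This proves the claim.

**Step 3. Many columns satisfy short relations.**

There is a set $I\subseteq[n]$ with
$$|I|\le k/2,\qquad |I\cap I_m|\ge\varepsilon\delta n/64\quad\text{for all }m\le2T.\tag{8}$$
Indeed, include each index independently with probability $\varepsilon/8$. Chernoff's inequality and a union bound over the polynomially many $m$ show that (8) holds with positive probability.

Choose $F\subseteq[n]\setminus I$ maximal such that $z_1,\dots,z_k$ and the columns $B_i$, $i\in F$, satisfy no nontrivial integer relation with coefficients bounded by $T$ in absolute value. Their combinations with coefficients in $\{0,\dots,T\}$ are then distinct. Hence $(T+1)^{k+|F|}\le(4nT+1)^n$, which gives
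$$k+|F|\le n+2n/C_0\le n+k/4.$$
So $J=[n]\setminus(I\cup F)$ has at least $k/4$ elements. Define
$$\mathcal P_0=\Big\{\sum_{i\in F}u_iB_i+\sum_tc_tz_t:\ u_i,c_t\in\mathbb Z\cap[-T,T]\Big\}.$$
By maximality of $F$, each $j\in J$ satisfies
$$mB_j\in\mathcal P_0\quad\text{for some integer }1\le m\le T.\tag{9}$$

**Step 4. The union bound.**

Fix $V\in\mathcal V$ for which $z_1,\dots,z_k$ are defined. Fix disjoint sets $I,J$ with $|J|\ge k/4$, and put $F=[n]\setminus(I\cup J)$. Reveal all entries of $B$ except the block $I\times J$ and, in Model S, its mirror image. The hidden vectors $B_{I,j}$, $j\in J$, are independent and have independent entries.

The revealed entries determine $\mathcal P_0$. For each $j\in J$, they therefore determine the list $\mathcal L_j\subseteq\Omega^I$ of values of $B_{I,j}$ for which (9) holds. Let $\mathcal E(V,I,J)$ be the event that, for every $j\in J$, the list $\mathcal L_j$ has product measure at most $T\beta^{\varepsilon\delta n/64}$ and contains $B_{I,j}$. Conditioning on the revealed entries gives
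$$\mathbb P(\mathcal E(V,I,J))\le\big(T\beta^{\varepsilon\delta n/64}\big)^{k/4}\le e^{-2cn^2}$$
for some $c>0$.

Suppose that Steps 1–3 produce the triple $(V,I,J)$ from $B$. We check that $\mathcal E(V,I,J)$ holds. Let $\Delta\in\{1,2\}$ be the gap between the two elements of $\Omega$. Consider two completions of column $j$ that satisfy (9) with the same $m$ and agree outside $I_{\Delta m}$. Their difference is $\Delta y$, where $y$ is ternary and supported on $I_{\Delta m}$. Since $\Delta my\in\mathcal P_0-\mathcal P_0\subseteq\mathcal P$, condition (6) forces $y=0$.

Thus, for each $m$, the coordinates in $I\cap I_{\Delta m}$ are determined by the others. By (8), $\mathcal L_j$ has measure at most $T\beta^{\varepsilon\delta n/64}$. By (9), it contains $B_{I,j}$.

By Lemma 4 there are at most $3^n|\mathcal V|=e^{o(n^2)}$ triples. The theorem follows. ∎

## 5. A short list for the missing column

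We first record two standard estimates.

**Lemma 6.** Fix $\eta>0$. In either model, the following hold with probability at least $1-e^{-cn^2}$, for some $c>0$.

1. The corank of $B$ is at most $\eta n$. If $B$ is nonsingular, then $2(\mathbb Z^n/B\mathbb Z^n)$ is generated by at most $\eta n$ elements.
2. At most $\eta n$ singular values of $B$ are smaller than $n^{2/5}$.

*Proof.* (1) Over any field, a column basis of a symmetric matrix indexes a nonsingular principal submatrix. The complementary principal block is then determined by the other entries. So in Model S, the probability that the corank modulo $\ell$ is at least $r$ is at most $2^n\beta^{r(r-1)/2}$.

Take $r=\lceil\eta n\rceil$ and sum over $\ell\le n!$. This range includes $2$ and every prime factor of a nonzero determinant. The claim follows, since the minimal number of generators of a finite cokernel is the largest corank modulo a prime.

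In Model I, change the signs of rows and columns so that the first row and column consist of ones, and then eliminate them. This shows that $B$ is equivalent over $\mathbb Z$ to $(1)\oplus2B'$, where $B'$ is a uniform $0/1$ matrix of order $n-1$. Hence $2\operatorname{coker}B\cong\operatorname{coker}B'$. The preceding argument applies to $B'$, with the bound $4^n2^{-r^2}$.

(2) We use the concentration argument of [GZ]. Let $Y=B/\sqrt n$ in Model S, and let $Y=n^{-1/2}\begin{pmatrix}0&B\\B^T&0\end{pmatrix}$ in Model I. For $\gamma>0$ put
$$f(t)=\max(2\gamma-|t|,0)=\tfrac12|t-2\gamma|+\tfrac12|t+2\gamma|-|t|,\qquad Z=\tfrac1n\operatorname{tr}f(Y).$$
By the Wigner and Marchenko–Pastur laws, the limiting spectral distribution of $Y$ has bounded density. (The rank one mean and the bounded diagonal in Model S do not affect the limit.) So $\mathbb EZ\le C_p\gamma^2$ for large $n$.

Each function $n^{-1}\operatorname{tr}|Y-a\,\mathrm{Id}|$ is convex and $O(1/n)$-Lipschitz in the independent entries. Talagrand's inequality for convex Lipschitz functions therefore gives $Z\le(C_p+1)\gamma^2$ with probability at least $1-e^{-cn^2}$. Each singular value of $B$ below $\gamma\sqrt n$ contributes at least $\gamma/n$ to $Z$. Take $\gamma=\eta/(C_p+1)$. ∎

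For nonsingular $B$, put $D=|\det B|$. Let $q(x)$ be the order of $x$ in $\mathbb Z^n/B\mathbb Z^n$; equivalently, it is the least common denominator of $B^{-1}x$. Let $\mathcal X_\delta(B)$ be the set of $x\in\Omega^n$ that satisfy at least one of the following conditions.

* **(a)** $D\le n^{3n/10}$ and $|B^{-1}x|\le n^2$.
* **(b)** The largest divisor of $D$ coprime to $q(x)$ is at least $n^{\delta n}$.
* **(c)** $B$ is symmetric, $x^TB^{-1}x\in\mathbb Z$, and $q(x)\ge(2D)^{1/3}n^{\delta n}$.

**Proposition 7.** For all $\varepsilon,\delta\in(0,1)$ there is $c>0$ such that, in either model,
$$\mathbb P\big(B\text{ is nonsingular and }|\mathcal X_\delta(B)|>e^{\varepsilon n}\big)\le e^{-cn^2}.$$

*Proof.* Choose $\gamma>0$ so small that
$$1+\sum_{j\le\lceil\gamma n\rceil}\binom nj3^j\le e^{\varepsilon n/2}.$$
Put $\delta'=\min(\gamma\delta,1/20)$. Take $\eta$ from Theorem 5 for the parameters $\varepsilon/2$ and $\delta'$. Decreasing $\eta$ only shrinks the class of traps, so we may assume $\eta\le1/50$.

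Assume that the conclusions of Lemma 6 hold. Then every lattice between $B\mathbb Z^n$ and $\mathbb Z^n$ satisfies the first part of (T2). By Theorem 5, it suffices to catch all of $\mathcal X_\delta(B)$ with at most $e^{\varepsilon n/2}$ traps having parameters $(\delta',\eta)$.

*Condition (a).* Suppose $D\le n^{3n/10}$. Let $r\le\eta n$ be the number of singular values below $n^{2/5}$, and let $P$ project onto the corresponding right singular vectors. Put $K=n^{-2}PB^{-1}$. Then $|KB_j|\le1$, and
$$\det(\mathrm{Id}+K^TK)^{1/2}\ge n^{-2r}\,n^{2(n-r)/5}/D\ge n^{n/20}.$$
So $(\mathbb Z^n,K)$ is a trap, and it catches every $x$ satisfying (a).

For the other two conditions, we attach to each prime $\ell\mid D$ at most three lattices between $B\mathbb Z^n$ and $\mathbb Z^n$. Each has index a power of $\ell$.

*Condition (b).* Attach the lattice $\{y\in\mathbb Z^n:\ell\nmid q(y)\}$, which has index $\ell^{\nu_\ell(D)}$. If $x$ satisfies (b), the lattices of this kind containing $x$ have indices whose product is at least $n^{\delta n}$.

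*Condition (c).* Suppose $B$ is symmetric. Write $b(x,y)=x^TB^{-1}y$ and $t=\lfloor\nu_\ell(2D)/3\rfloor$. Form a graph on $\{x\in\Omega^n:b(x,x)\in\mathbb Z\}$ by joining $x$ and $y$ when $\nu_\ell(b(x,y))<-t$. It has no loops.

It also has no triangles. Given vertices $x_1,x_2,x_3$, let $X$ be the matrix with these columns, and put $b_{ij}=b(x_i,x_j)$. Then
$$\det\begin{pmatrix}B&X\\X^T&\operatorname{diag}(b_{11},b_{22},b_{33})\end{pmatrix}=-2\det B\cdot b_{12}b_{13}b_{23}.$$
The left side is an integer. For a triangle, the right side would have valuation at most $\nu_\ell(2D)-3t-3<0$.

For a vertex $z$, put $\Lambda_z=\{y\in\mathbb Z^n:\nu_\ell(b(y,z))\ge-t\}$. This lattice contains $B\mathbb Z^n$. The image of the map $y\mapsto b(y,z)$ in $\mathbb Q/\mathbb Z$ is cyclic of order $q(z)$. So $\Lambda_z$ has index $\ell^{\max(0,\nu_\ell(q(z))-t)}$.

If the graph has vertices, choose one, $z$, maximizing $\nu_\ell(q(z))$. If $z$ has neighbours, choose a neighbour $z'$ maximizing the same quantity among them. Attach $\Lambda_z$ and $\Lambda_{z'}$ to $\ell$.

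A vertex $x$ not adjacent to $z$ lies in $\Lambda_z$. A vertex adjacent to $z$ is not adjacent to $z'$, so it lies in $\Lambda_{z'}$. In either case $x$ lies in an attached lattice of index at least $\ell^{\nu_\ell(q(x))-t}$. If $x$ satisfies (c), the product of these indices over $\ell\mid D$ is at least $q(x)/(2D)^{1/3}\ge n^{\delta n}$.

*Counting the traps.* Since $D\le n!$, at most $n$ primes divide $D$. For $x$ satisfying (b) or (c), we have found attached lattices containing $x$, at most one per prime, whose indices have product at least $n^{\delta n}$.

Keep the $\lceil\gamma n\rceil$ lattices of largest index, or all of them if there are fewer. Their indices are pairwise coprime, so their intersection $\Lambda$ has index at least $n^{\gamma\delta n}$. Thus $(\Lambda,0)$ is a trap catching $x$. By the choice of $\gamma$, at most $e^{\varepsilon n/2}$ traps are used in total. ∎

## 6. Dependencies among few columns

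Call every prime *admissible* in Model S, and every odd prime admissible in Model I. A matrix is *$\alpha$-spread* if every set of at most $\alpha n$ columns is independent modulo every admissible prime. For such a matrix, each primitive integer kernel vector $v$ satisfies
$$|\{i:\ell\nmid v_i\}|>\alpha n\qquad\text{for every admissible }\ell.\tag{10}$$
Put $a=\sqrt{\theta(\theta^2+(1-\theta)^2)}$ in Model S, and $a=3/8$ in Model I. The next lemma adapts a standard argument; compare [KKS].

**Lemma 8.** For each $\varepsilon>0$ there is $\alpha\in(0,1/10)$ with the following property. The probability that the columns of $B$ are nonzero and distinct up to sign, but $B$ is not $\alpha$-spread, is at most $a^ne^{\varepsilon n}$.

*Proof.* Work over $\mathbb Q$ or over $\mathbb F_\ell$ with $\ell$ admissible. We first show that a linear form in independent entries $\xi_i$, with at least three nonzero coefficients $w_i$, takes each value with probability at most $a$. By conditioning, it suffices to treat exactly three terms.

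In Model S, let $\mu_i$ be the law of $w_i\xi_i$, so that $\|\mu_i\|_2^2=\theta$. The inner product of $\mu_1$ with a nontrivial translate of itself is at most $2p(1-p)=1-\theta$. Hence $\|\mu_1*\mu_2\|_2^2\le\theta^2+(1-\theta)^2$. Cauchy–Schwarz gives $\|\mu_1*\mu_2*\mu_3\|_\infty\le a$.

In Model I, a level set contains no two adjacent vertices of $\{\pm1\}^3$. If it had four elements, it would be a parity class. That forces $w_1+w_2=w_1-w_2=0$, which is impossible.

Now consider the event in the lemma. Some set $I$ of $s$ columns, with $3\le s\le\alpha n$, is minimally dependent modulo an admissible prime $\ell$. Choose a set $J$ of at most $2s$ rows such that $B_{J,I}$ has the same rank as $B_{[n],I}$, both over $\mathbb Q$ and modulo $\ell$.

If the columns in $I$ are dependent over $\mathbb Q$, they are minimally dependent there, and we work over $\mathbb Q$. Otherwise $\ell$ divides all $s\times s$ minors of $B_{J,I}$, and one of these minors is nonzero. So $B_{J,I}$ determines a list of at most $n^2$ possible fields. For each field, it determines the dependency up to scaling.

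For fixed $I,J$, the rows outside $I\cup J$, restricted to $I$, are independent of each other and of $B_{J,I}$. Each satisfies the dependency with probability at most $a$. The total probability is therefore at most
$$n^2\Big(\sum_{j\le2\alpha n}\binom nj\Big)^2a^{n-3\alpha n}.$$
This is at most $a^ne^{\varepsilon n}$ when $\alpha$ is small. ∎

## 7. Symmetric matrices

### Proof of Theorem 2

Fix a small $\varepsilon>0$. Take $\alpha$ from Lemma 8 and put $\delta=\alpha/40$.

Call an index *typical* if the number of ones in that column is within $\varepsilon n$ of $pn$. For any $s$ fixed columns, the entries outside the corresponding $s$ rows are independent. For constant $s$, Hoeffding's inequality therefore bounds the probability of having at least $s$ atypical indices by $n^s(2e^{-\varepsilon^2n})^s$. Choose $s=s(\varepsilon)$ so that this is at most $4^{-n}$.

Suppose the event in (1) holds. By Lemmas 6 and 8, after discarding probability $O(\kappa^ne^{\varepsilon n})$ we may assume that:

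* $A$ is $\alpha$-spread;
* fewer than $s$ indices are atypical;
* $N=\operatorname{rank}A\ge(1-\varepsilon)n$.

Add one index to a column basis of $A$, obtaining a set $J$ of size $N+1$. There is a primitive integer kernel vector $v$ of $A$ supported on $J$. The matrix $A_{J,J}$ has rank $N$, so
$$\operatorname{adj}A_{J,J}=\pm g\,v_Jv_J^T$$
for a positive integer $g$.

For an index $i$ with $v_i\ne0$, put $B=A_{J\setminus i,J\setminus i}$ and $x=A_{J\setminus i,i}$. The adjugate formula and the equation $Av=0$ give
$$D=gv_i^2,\qquad B^{-1}x=-v_{J\setminus i}/v_i,\qquad q(x)=|v_i|,\qquad x^TB^{-1}x=A_{ii}.\tag{11}$$

**Claim.** There is a typical index $i$ with $v_i\ne0$ and $x\in\mathcal X_\delta(B)$.

Here $B$ has order $N$, so $N$ replaces $n$ in conditions (a)–(c).

*Case 1: $g\ge N^{N/20}$.* Let $g_i$ be the largest divisor of $g$ coprime to $v_i$; it equals $1$ when $v_i=0$. By (10),
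$$\sum_i\log g_i\ge\alpha n\log g.$$
The atypical indices contribute at most $s\log g$. So some typical $i$ has $g_i\ge g^{\alpha/2}\ge N^{\delta N}$. For this $i$ we have $v_i\ne0$, and condition (b) holds.

*Case 2: $g<N^{N/20}$.* Let $I$ index the $s$ largest coordinates of $v$ in absolute value, and put $\mu=\min_{j\in I}|v_j|$. By (10), $\mu>0$.

The columns in $I$ are independent, so they contain an invertible $s\times s$ submatrix $Y$. The equation $Av=0$ gives $\|Yv_I\|_\infty\le n\mu$. Cramer's rule then gives $\|v\|_\infty\le s!\,n\mu$. Choose a typical $i\in I$. By (11),
$$|B^{-1}x|\le s!\,n^{3/2}\le N^2.$$
If $D\le N^{3N/10}$, condition (a) holds. Otherwise $q(x)=(D/g)^{1/2}\ge N^{N/8}$, and so
$$\frac{q(x)^3}{2D}=\frac{q(x)}{2g}\ge\tfrac12N^{3N/40}\ge N^{3\delta N}.$$
Then condition (c) holds. This proves the claim.

Now fix $J$ and $i$. The matrix $B$ follows Model S, and $x$ is independent of $B$. By Proposition 7, outside an event of probability $e^{-cn^2}$, either $B$ is singular or $|\mathcal X_\delta(B)|\le e^{\varepsilon n}$.

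If $i$ is typical, then $x$ has at least $(p-2\varepsilon)n$ ones and at least $(1-p-2\varepsilon)n$ zeros. Each such value of $x$ has probability at most $\kappa^n(p(1-p))^{-2\varepsilon n}$. Summing over $J$ and $i$, the remaining probability is at most
$$n\sum_{j\le\varepsilon n}\binom nj\Big(e^{-cn^2}+e^{\varepsilon n}\kappa^n(p(1-p))^{-2\varepsilon n}\Big).$$
Since $\varepsilon$ is arbitrary, (1) follows.

For $G(n,p)$, a given column vanishes with probability $(1-p)^{n-1}$. Two given columns are equal with probability $(1-p)\theta^{n-2}$. Any two distinct events of these kinds occur together with probability $O(\lambda^n)$, where
$$\lambda=\max\{(1-p)^2,\ (1-p)\theta,\ \theta^2,\ p^3+(1-p)^3\}<\theta.$$
Bonferroni's inequalities and (1) now give (2), as well as the assertion for $p=1/2$. ∎

### Proof of Theorem 1

Write $Q_n=(q_{ij})$. Take the Schur complement of $q_{11}$ and rescale its rows and columns. This shows that $Q_n$ is singular exactly when
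$$\Big(\tfrac12\big(1-q_{11}q_{1i}q_{1j}q_{ij}\big)\Big)_{2\le i,j\le n}$$
is singular. The latter is a uniformly random symmetric $0/1$ matrix of order $n-1$. It has a zero column or two equal columns with probability $O(n^22^{-n})$. Conditioning on its diagonal and applying (1) with $p=1/2$ proves the upper bound.

For the lower bound, the first two rows of $Q_n$ are equal with probability $2^{-n}$. ∎

## 8. Independent entries

For $v\ne0$, let $\rho(v)=\mathbb P(X\cdot v=0)$, where $X$ is uniform in $\{\pm1\}^n$. We use three published results.

* **Erdős [E].** If $v$ has $s$ nonzero coordinates, then $\rho(v)\le s^{-1/2}$.
* **Tao–Vu [TV1, Proposition 2.5].** Fix $\varepsilon>0$. The probability that the rows of $M_n$ span a hyperplane $v^\perp$ with $(3/4+\varepsilon)^n<\rho(v)\le50/\sqrt n$ is $o(1)^n$.
* **Jain–Sah–Sawhney [JSS2].** A uniform $n\times n$ $0/1$ matrix has corank at least $2$ with probability $(1/4+o(1))^n$. By the reduction in Lemma 6, the same holds for $M_n$.

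The rate $3/8$ will arise as a product. One row costs $(3/4+o(1))^n$ by the Tao–Vu estimate, and one column costs $2^{-n+o(n)}$ by Proposition 7.

### Proof of Theorem 3

Let $\mathcal E$ be the event that two rows or two columns of $M=M_n$ agree up to sign. It is a union of $4\binom n2$ events of probability $2^{-n}$, whose pairwise intersections have probability $O(4^{-n})$. Hence
$$\mathbb P(\mathcal E)=2n(n-1)2^{-n}+O(n^44^{-n}).$$
It suffices to show that $\mathbb P(\det M=0,\ \mathcal E^c)=(3/8+o(1))^n$.

*Lower bound.* The first four columns sum to zero with probability $(3/8)^n$. Conditionally on this event, the rows remain independent, and $\mathcal E$ has probability $O(n^2(2/3)^n)$.

*Upper bound.* Fix a small $\varepsilon>0$ and take $\alpha$ from Lemma 8. After discarding probability $O((3/8)^ne^{\varepsilon n})$, we may assume that $M$ has corank one and that both $M$ and $M^T$ are $\alpha$-spread. Let $u,v$ be primitive integer vectors with $u^TM=0$ and $Mv=0$.

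Suppose $\rho(v)>50/\sqrt n$. By (10) and Erdős's bound, the support of $v$ has size $s$ with $\alpha n<s<n/2500$. Given the support, some $s-1$ rows determine $v$ up to sign. Each other row is orthogonal to $v$ with probability at most $(\alpha n)^{-1/2}$. So this case has probability at most $4^n(\alpha n)^{-n/4}=o(1)^n$.

The same argument applies to $u$. Using the Tao–Vu estimate for $M$ and $M^T$, we may therefore also assume that
$$\rho(u),\rho(v)\le(3/4+\varepsilon)^n.\tag{12}$$

Write $\operatorname{adj}M=\pm g\,vu^T$, with $g$ a positive integer. Put $N=n-1$ and $\delta=\alpha/20$. When $u_iv_j\ne0$, let $B$ be $M$ with row $i$ and column $j$ deleted, and let $x$ be column $j$ with entry $i$ deleted. Then
$$D=g|u_iv_j|,\qquad B^{-1}x=-v_{[n]\setminus j}/v_j,\qquad q(x)=|v_j|.$$

We claim that, after possibly transposing $M$, some such pair $i,j$ has $x\in\mathcal X_\delta(B)$. First choose $i,j$ to maximize $|u_i|$ and $|v_j|$. If $D\le N^{3N/10}$, then condition (a) holds, because $|B^{-1}x|\le\sqrt n$.

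Otherwise, after possibly transposing, $Z=g|u_i|\ge N^{3N/20}$. Keep $i$ and choose $j$ again, as follows. Let $Z_j$ be the largest divisor of $Z$ coprime to $v_j$.

* If the power of $2$ in $Z$ is at least $\sqrt Z$, choose $j$ with $v_j$ odd. Then $Z_j\ge\sqrt Z$.
* Otherwise the odd part of $Z$ is at least $\sqrt Z$. By (10), $\sum_j\log Z_j\ge\frac12\alpha n\log Z$. So some $j$ has $Z_j\ge Z^{\alpha/2}$.

In both cases $v_j\ne0$ and condition (b) holds. This proves the claim.

Finally, fix $i,j$. Reveal $B$, then $x$, and then row $i$. By Proposition 7, the probability that $B$ is nonsingular and $x\in\mathcal X_\delta(B)$ is at most $e^{-cn^2}+e^{\varepsilon n}2^{-N}$. Together, $B$ and $x$ determine $v$ up to sign. Row $i$ is independent of them. If $v$ satisfies (12), this row is orthogonal to $v$ with probability at most $(3/4+\varepsilon)^n$.

Summing over $i,j$ and the two orientations, the remaining probability is at most
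$$2n^2\big(e^{-cn^2}+e^{\varepsilon n}2^{1-n}\big)(3/4+\varepsilon)^n.$$
Since $\varepsilon$ is arbitrary, the theorem follows. ∎
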